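\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema*}{Theorem A}
\newtheorem*{theoremb*}{Theorem B}
\newtheorem*{theoremc*}{Theorem C}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Bilinear maximal functions in high dimensions]{Bilinear maximal functions and truncated fractional integrals in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $1<p,q<\infty$ with $1/r=1/p+1/q\geq 1$, the bilinear Hardy--Littlewood maximal function over Euclidean balls in $\R^n$ is shown to have norm $n^{1/r-1+o(1)}$ from $L^p\times L^q$ to $L^r$. Thus Stein's dimension-free theorem fails below $L^1$. In contrast, the maximal normalized truncations of a bilinear fractional integral of fixed order, and the bilinear Poisson maximal function, obey dimension-free bounds for all $p,q>1$.
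\end{abstract}

\maketitle

\section{Introduction}

A celebrated theorem of Stein says that the $L^p$ bounds for the Hardy--Littlewood maximal function do not depend on the dimension. In this paper we ask what becomes of this fact for the bilinear averages that underlie the bilinear Hilbert transform and the bilinear fractional integrals
$$BI_\al(f,g)(x)=\int_{\R^n}\frac{f(x-y)g(x+y)}{|y|^{n-\al}}\,dy$$
of Grafakos \cite{G}, Kenig and Stein \cite{KS}, and Grafakos and Kalton \cite{GK}. In their study of the commutators of $BI_\al$, B\'enyi, Dami\'an, Moen and Torres \cite{BDMT} split the integral at $|y|=R$ and control the pieces by a bilinear fractional maximal operator. We normalize the local piece to have mass one and, for $0<\al\le n$, we consider
$$BI_\al^*(f,g)(x)=\sup_{R>0}\frac{\al}{|S^{n-1}|R^\al}\int_{|y|<R}\frac{|f(x-y)g(x+y)|}{|y|^{n-\al}}\,dy.$$
The case $\al=n$ is the \emph{bilinear Hardy--Littlewood maximal function}
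$$BM(f,g)(x)=\sup_{R>0}\frac1{|B_R|}\int_{B_R}|f(x-y)g(x+y)|\,dy.$$
We write $N_{n,\al}(p,q)$ for the norm of $BI_\al^*:L^p\times L^q\to L^r$, where $1/r=1/p+1/q$.

Let $M$, $P^*$ and $W^*$ be the maximal operators of centered Euclidean balls, of the Poisson semigroup and of the heat semigroup. The linear theory that we need is due to Stein \cite{S70,S83} and Stein and Str\"omberg \cite{SS}.

\begin{theorema*}
For $1<p<\infty$, the norm of $M$ on $L^p(\R^n)$ is bounded independently of $n$. The norms of $P^*$ and $W^*$ on $L^p(\R^n)$ are at most $Cp'$, and $P^*$ is of weak type $(1,1)$ with constant $C$, where $C$ is absolute.
\end{theorema*}

H\"older's inequality gives $BI^*_\al(f,g)\le (M|f|^{p/r})^{r/p}(M|g|^{q/r})^{r/q}$. Hence $N_{n,\al}(p,q)$ is bounded uniformly in $n$ and $\al$ when $r>1$. The range $r\le1$ is much deeper, already on the line. There it was opened by Lacey \cite{L} and completed only recently by Alves and Grafakos \cite{AG1}.

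\begin{theoremb*}
Let $n=1$ and $1<p,q<\infty$. Then $BM:L^p\times L^q\to L^r$ is bounded for $r>2/3$ {\rm(Lacey)}, and in fact for all $r>1/2$ {\rm(Alves and Grafakos)}.
\end{theoremb*}

Alves and Grafakos also obtained the full range for the bilinear Hilbert transform \cite{AG2}. The commutators of that operator, whose boundedness was asked about in \cite{BDMT}, had been treated in the Lacey--Thiele range in \cite{BMMST}.

Below $L^1$ these results say nothing about large $n$. The method of rotations needs Minkowski's inequality, and the usual localization to cubes loses a factor $C^n$ at a single scale. We know of no earlier estimate for $r<1$ with subexponential dependence on the dimension.

Our goal is to find the true dependence. Theorem~\ref{main} shows that, for all $p,q>1$ with $r\le1$,
$$N_{n,\al}(p,q)=\al^{\frac1r-1+o(1)}\qquad\text{as }\al\to\infty,\text{ uniformly in }n\geq\al,$$
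and that $N_{n,\al}(p,q)$ stays bounded when $\al$ does. So each fixed order $\al$ has a dimension-free theory in the full range of exponents, while the norm of $BM$ is $n^{1/r-1+o(1)}$. We do not remove the $o(1)$. The upper bounds follow from a dimension-free estimate at the endpoint $(1,1,1/2)$, Theorem~\ref{endpoint}. From Theorem B we use only Lacey's $L^2\times L^2\to L^1$ bound, and only for error terms. In particular, the case $n=1$ gives a different proof of the bounds in \cite{AG1}.

The main step is a computation of high moments of the adjoint operator. A product of adjoints at coarse scales is a positive average of product functions at finer scales, and a product function can be handled by linear maximal inequalities. This use of dual functions is related to Walsh's reducible functions \cite{W} and to the sifting of Kelley and Meka \cite{KM}. Moments of autocorrelations appear, in another way, in \cite{AG2}, and an endpoint estimate with logarithmic loss is also the route taken in \cite{AG1}. Our reduction of the number of scales follows Bourgain's division into Fourier structured and uniform parts \cite{B}. The comparison of balls with Poisson kernels comes from \cite{SS}.

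We will pass from sets to functions by the multilinear Marcinkiewicz theorem; see \cite{GK} and, for the behavior of the constant, \cite{GLLZ}.

\begin{theoremc*}
Suppose that a bi-sublinear operator is of restricted weak type $(p_i,q_i,r_i)$ with constant $B$, where $1/r_i=1/p_i+1/q_i$, $i=1,2,3$. If $(1/p,1/q)$ is interior to the triangle with vertices $(1/p_i,1/q_i)$, then the operator maps $L^p\times L^q$ to $L^r$ with norm at most $CB$, where $C$ depends only on the exponents.
\end{theoremc*}

Unless stated otherwise, $C$ and $c$ are positive absolute constants. In particular, they never depend on $n$. All sets are Borel, $\av{h}{Q}$ is the mean of $h$ over $Q$, and $\sigma$ is the normalized measure on the sphere.

\section{Dependence on the dimension for the class $\{BI_\al^*\}$}

Our main result is the following.

\begin{theorem}\label{main}
Let $1<p,q<\infty$, $\frac1r=\frac1p+\frac1q\geq1$ and $\ep>0$. There is $C=C(p,q,\ep)$ such that, for all $n\geq1$ and $0<\al\le n$,
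$$C^{-1}(1+\al)^{\frac1r-1}\le N_{n,\al}(p,q)\le C(1+\al)^{\frac1r-1+\ep}.$$
\end{theorem}

In polar coordinates, $BI^*_\al$ averages $|f(x-t\omega)g(x+t\omega)|$ against the measure $\al R^{-\al}t^{\al-1}dt\,d\sigma(\omega)$ on $(0,R)\times S^{n-1}$. For $\al\le1$ the radial density is decreasing, and for $\al\geq1$ it is at most $\al/R$. Thus
\begin{equation}\label{compare}
BI^*_\al\le\max(1,\al)\,BI_1^*,
\end{equation}
and the upper bound will follow from an estimate for $\al=1$.

\begin{theorem}\label{endpoint}
For all $n\geq1$, all sets $F,G\subset\R^n$ of finite measure and all $0<\la<1$,
$$|\{BI_1^*(\1_F,\1_G)>\la\}|\le C\log^4(2/\la)\Big(\frac{|F||G|}{\la}\Big)^{1/2}.$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{endpoint}]
We start with the lower bound. Testing on large balls gives $N_{n,\al}\geq1$, so we may assume $\al\geq6$. As in Behrend's construction, we exploit the parallelogram law. Let
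$$F=\{y\in B_Y:\operatorname{dist}(|y|^2,\mathbb Z)\le3/\al\}.$$
Then $|F|/|B_Y|\to6/\al$ as $Y\to\infty$. Given $x$, choose $R^2\in[1,2]$ with $|x|^2+R^2\in\mathbb Z$. Let $t$ be a random point of $B_R$ with density proportional to $|t|^{\al-n}$. The event $|t|^2\geq R^2(1-1/\al)$ has probability $1-(1-1/\al)^{\al/2}>1/3$.

Conditionally on this event, $t/R$ has a fixed integrable density. By the Riemann--Lebesgue lemma, $2x\cdot t$ becomes equidistributed modulo $1$ as $|x|\to\infty$. So, for large $|x|$, it lies within $1/\al$ of an integer with conditional probability at least $1/\al$. In that case both numbers $|x\pm t|^2=|x|^2+|t|^2\pm2x\cdot t$ lie within $3/\al$ of an integer. Hence $BI_\al^*(\1_F,\1_F)(x)\geq1/(3\al)$ for all large $|x|\le Y-2$. Letting $Y\to\infty$, we get $N_{n,\al}\geq(3\al)^{-1}(\al/6)^{1/r}$.

For the upper bound we may assume $\al\geq1$. Let $d(\la)=|\{BI_\al^*(\1_F,\1_G)>\la\}|$, which vanishes for $\la\geq1$, and let $\delta>0$ be small. By \eqref{compare}, Theorem~\ref{endpoint} and Theorem A, for $\la<1$,
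$$d(\la)\le C_\delta(\al/\la)^{\frac12+\delta}(|F||G|)^{\frac12},\qquad d(\la)\le C_\delta\la^{-1-\delta}|F|,\qquad d(\la)\le C_\delta\la^{-1-\delta}|G|.$$
The geometric mean of these bounds with weights $2(1-r+\delta)$, $r/q'-\delta$ and $r/p'-\delta$ is
$$\la^rd(\la)\le C_\delta\,\al^{1-r+2\delta}|F|^{r/p}|G|^{r/q}.$$
This holds for all $p,q>1$ with $r\le1$, and for $r>1$ we have a uniform bound. It remains to apply Theorem C on a small triangle around $(1/p,1/q)$.
\end{proof}

\noindent{\bf Remark.} By \eqref{radial} below, the bilinear Poisson maximal function is at most $C\,BI_1^*$. So it has dimension-free bounds for all $p,q>1$. The same is true for the local parts of the commutators in \cite{BDMT}, uniformly in $\al\geq0$, since for Lipschitz $b$
$$\sup_{R>0}\frac1{|S^{n-1}|R^{\al+1}}\int_{|y|<R}\frac{|b(x-y)-b(x)|}{|y|^{n-\al}}|f(x-y)g(x+y)|\,dy\le\|\nabla b\|_\infty BI_1^*(f,g)(x).$$

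\medskip
The rest of the paper is devoted to Theorem~\ref{endpoint}.

\section{Averages and product functions}

Let $P(t)=c_nn^{-1/2}(n^{-1}+|t|^2)^{-(n+1)/2}$ be the Poisson kernel at height $n^{-1/2}$, where $c_n=\Gamma(\frac{n+1}2)\pi^{-(n+1)/2}$. Let $k(t)=P(t)\min\{1,(2-|t|)_+\}$, and write $P_\rho$, $k_\rho$ for the $L^1$ dilates of $P$, $k$. We have $c_n|S^{n-1}|\approx\sqrt n$. Hence the radial density $\varphi(\varrho)=|S^{n-1}|\varrho^{n-1}P(\varrho)$ is comparable to $\varrho^{-2}(1+\frac1{n\varrho^2})^{-(n+1)/2}$, and
\begin{equation}\label{radial}
c\,\1_{[1/2,1]}(\varrho)\le\varphi(\varrho)\le C(1+\varrho^2)^{-1}.
\end{equation}
Since $|\nabla\log P|\le n^2$, for $0<\ep\le1/4$ and $|h|\le\ep\rho/n^2$ we also have
\begin{equation}\label{harnack}
P_\rho(t+h)\le2P_\rho(t),\qquad|k_\rho(t+h)-k_\rho(t)|\le4\ep P_\rho(t).
\end{equation}
Define
$$A_\rho(f,g)(x)=\int k_\rho(t)f(x+t)g(x-t)\,dt,\qquad D_\rho(h,g)(y)=\int k_\rho(t)h(y-t)g(y-2t)\,dt,$$
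and let $D_\rho^+$ be defined like $D_\rho$, with $P_\rho$ in place of $k_\rho$. The operator $A_\rho$ is symmetric in $f,g$, and $\int hA_\rho(f,g)=\int fD_\rho(h,g)$. By \eqref{radial}, for $f,g\geq0$,
\begin{equation}\label{dyadic}
BI_1^*(f,g)\le C\sup_{\rho\in2^{\mathbb Z}}A_\rho(f,g).
\end{equation}

Fix a finite set $\mathcal R$ of consecutive powers of two. A \emph{selection} is a family of disjoint sets $E_\rho$, $\rho\in\mathcal R$, of total measure at most $1$. Its \emph{value} on $(f,g)$ is $\sum_\rho\int_{E_\rho}A_\rho(f,g)$. It has \emph{complexity at most} $J$ if there are sets $\Omega_\rho\supset E_\rho+B_{\rho/J}$ such that
$$\sum_\rho|\Omega_\rho|\le J\qquad\text{and}\qquad\sum_\rho\1_{\Omega_\rho}\le J.$$

We record two consequences of duality. For $h_\rho\geq0$, $m\geq1$ and any selection,
\begin{equation}\label{duals}
\Big\|\sum_\rho P_\rho*h_\rho\Big\|_m\le Cm\Big\|\sum_\rho h_\rho\Big\|_m,\qquad\Big\|\sum_\rho D_\rho^+(\1_{E_\rho},|g|)\Big\|_2\le C\|g\|_2.
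\end{equation}
The first bound follows from Theorem A. The second follows from \eqref{radial}, Lacey's $L^2\times L^2\to L^1$ bound on each line, and the method of rotations.

Our first lemma replaces the localization to cubes at a single scale.

\begin{lemma}\label{single}
If $g\geq0$ and $W^*g\le\beta/4$ on a set $E$, then $D_\rho^+(\1_E,g)\le\beta$ everywhere.
\end{lemma}

\begin{proof}
Since $P_\rho$ is an average of Gaussians, it suffices to treat a centered Gaussian vector $T$ of covariance $sI$. Let $W_s$ be the convolution with its law, let $N$ be an independent copy of $T$, and put $\mathcal G=\{W_{2s}g\le\beta/2\}$. For $x\in E$, the probability that $x+N\notin\mathcal G$ is at most $2W_{3s}g(x)/\beta\le1/2$. The vectors $N-T$ and $N+T$ are independent, and $y-2T=(y+N-T)-(N+T)$. Therefore
$$\E\,\1_E(y-T)g(y-2T)\le2\,\E\,\1_{\mathcal G}(y+N-T)g(y-2T)=2\,\E\,(\1_{\mathcal G}W_{2s}g)(y+N-T)\le\beta.\qedhere$$
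\end{proof}

We now separate the scales. Let $L\geq16n^4$ be a power of two and put $\ep_L=4n^4/L$. The set $\mathcal R$ splits into at most $2\log_2L$ \emph{classes} of the form $\rho_l=\rho_0L^{-2l}$. Within a class we write $E_l,\Omega_l,k_l,P_l$ for the objects attached to $\rho_l$. We let $\mathcal Q_l$ be the dyadic cubes of side $L\rho_l$, and $Q_l(v)$ the one containing $v$.

Given an index $j$, set
$$\ell=\rho_j/L,\qquad V=[0,\ell)^n\in\mathcal Q_{j+1},\qquad U=[0,n\ell)^n,\qquad U^*=U+[-\ell,\ell]^n.$$
For $l>j$, the points $v\in V$ within $2\rho_l$ of $\partial Q_l(v)$ form a proportion at most $\ep_L$ of $V$.

We will write $y=y_0+u+2v$, with $u\in U$ and $v\in V$. Averaging over $u,v$ and integrating over $y_0\in\R^n$ is the same as averaging over $u,v$ and integrating over $y$. For the scales $l\le j$, shift $t$ by $u+v$ and use \eqref{harnack}. This gives
\begin{equation}\label{coarse}
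\Big|D_{\rho_l}(h,g)(y)-\int k_l(t)\,g(y_0-u-2t)\,h(y_0+v-t)\,dt\Big|\le4\ep_LD_{\rho_l}^+(|h|,|g|)(y).
\end{equation}
The integral here is an average of products $a(u)b(v)$. For the scales $l>j$ we use instead the identity
\begin{equation}\label{fine}
D_{\rho_l}(h,g)(y)=\int k_l(v-v')\,h(y_0+u+v+v')\,g(y_0+u+2v')\,dv'.
\end{equation}
The next lemma tests the sum of these expressions against a product function. Its proof adapts the stopping time behind the Fefferman--Stein inequality \cite{FS}.

\begin{lemma}\label{product}
Fix $j$ and $y_0$, and let $1<\gamma\le2$. For $l>j$, let $H_l(u,v')\geq0$ be decreasing in $l$ and zero for $u\notin U^*$. Put
$$I_l(v)=\frac1{|U|}\int\int_{Q_l(v)}P_l(v-v')\,\1_{E_l}(y_0+u+v+v')\,H_l(u,v')\,dv'du.$$
Suppose that, for all $l>j$,
\begin{enumerate}[{\rm(a)}]
\item $I_l\le\delta$ on $V$;
\item $\int\int_QH_l^\gamma\,dv'du\le\delta^\gamma|U||Q|$ for every $Q\in\mathcal Q_l$ contained in $V$.
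\end{enumerate}
Then, for every $b:V\to[0,1]$ with mean $\bar b>0$,
$$\Big\langle b\sum_{l>j}I_l\Big\rangle_V\le C\gamma'\delta\,\bar b\log(2/\bar b).$$
\end{lemma}

\begin{proof}
For $i\geq0$, let $\mathcal S_i$ consist of the maximal cubes $Q\subset V$ in $\bigcup_{l>j}\mathcal Q_l$ with $\av bQ\geq2^i\bar b$. Then $\mathcal S_0=\{V\}$, the family $\mathcal S_i$ is empty for $i>\log_2(1/\bar b)$, and $2^i\sum_{Q\in\mathcal S_i}|Q|\le|V|$. Let $i(l,v)$ be the largest $i$ such that $Q_l(v)$ lies in a cube of $\mathcal S_i$.

For each $v$, the inequality $i(l+1,v)>i(l,v)$ holds for at most $\log_2(1/\bar b)$ values of $l$. By (a), these pairs $(l,v)$ contribute at most $\delta\bar b\log_2(1/\bar b)$.

Now fix $i$ and a cube $Q\in\mathcal S_i$, say $Q\in\mathcal Q_{l_0}$. Consider the pairs with $Q_l(v)\subset Q$ and $i(l,v)=i(l+1,v)=i$. Substitute $w=u+v'$ and put $H^w(v')=\1_Q(v')H_{l_0}(w-v',v')$. For fixed $w$ and $v$, at most one of the factors $\1_{E_l}(y_0+w+v)$ is nonzero. So these pairs contribute at most
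$$\frac1{|U||V|}\int\int_Qb(v)\sup_l\,P_l*H^w(v)\,dv\,dw,$$
where the supremum is over the $l$ just described.

The set where this supremum exceeds $\la$ is covered by cubes $Q_{l+1}(v)\subset Q$ on which $b$ has mean below $2^{i+1}\bar b$. By \eqref{harnack}, $P^*H^w>\la/2$ on each of them. Passing to maximal cubes and integrating in $\la$, we bound the inner integral by
$$2^{i+2}\,\bar b\int_QP^*H^w\le C\gamma'2^i\,\bar b\,|Q|^{1/\gamma'}\|H^w\|_\gamma.$$
The variable $w$ ranges over $U^*+Q$, which has measure at most $e^3|U|$. H\"older's inequality and (b) therefore bound the contribution by $C\gamma'\delta\,\bar b\,2^i|Q|/|V|$. We conclude by summing over $Q\in\mathcal S_i$ and then over $i$.
\end{proof}

We will apply the lemma together with the elementary bound
\begin{equation}\label{log}
\bar b\log(2/\bar b)\le C\log(1/\eta)\,(\bar b+\eta),\qquad0<\eta\le1/8.
\end{equation}

\section{Moment estimates for selections of bounded complexity}

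Fix a power of two $\Lambda$. Let $M_\Lambda g$ be the mean, over all translates of the dyadic grid, of the dyadic maximal function of $g$ restricted to cubes of side at most $\Lambda$. These functions increase with $\Lambda$, and we call their limit $\widetilde Mg$. By Doob's inequality, $\|\widetilde Mg\|_p\le p'\|g\|_p$.

\begin{proposition}\label{moments}
Let $K\geq\max(n,10)$, $0\le g\le1$ and $1/K\le\beta\le1$. Let $\{E_\rho\}$ be a selection of complexity at most $K$, and suppose that $W^*g+\widetilde Mg\le\beta/4$ on $\bigcup E_\rho$. If $|F|\geq1/K$, then
$$\sum_\rho\int_{E_\rho}A_\rho(\1_F,g)\le C\beta|F|\log^7K.$$
\end{proposition}

\begin{proof}
Let $m_0=\lceil\log K\rceil$ and $\eta=K^{-C_0m_0}$, where $C_0$ is a large absolute constant. Let $L$ be the least power of two with $\ep_L\le\eta$. There are at most $C\log^2K$ classes, and we fix one of them. Put
$$D_l=D_{\rho_l}(\1_{E_l},g),\qquad\Sigma=\sum_lD_l,\qquad X_m=\int\Sigma^m,\qquad\Theta=\sum_lP_l*\1_{E_l}.$$
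Since $\int_F\Sigma\le C|F|\,\|\Sigma\|_{m_0}$, it is enough to show that $\|\Sigma\|_{m_0}\le C\beta\log^5K$.

We have $X_1\le1$, and $D_l\le\beta$ by Lemma~\ref{single}. Use the obvious notation for partial sums of $\Sigma$. Then
$$\Sigma^{m+1}\le(m+1)\sum_l\Sigma_{\le l}^mD_l,\qquad\Sigma_{\le l}^m\le e\,\Sigma_{<l}^m+((m+1)\beta)^m.$$
Expanding $\Sigma_{<l}^m$, we obtain
\begin{equation}\label{recursion}
X_{m+1}\le e(m+1)\sum_{l_1,\dots,l_m}\int D_{l_1}\cdots D_{l_m}\,\Sigma_{>\max l_i}+(m+1)^{m+1}\beta^m.
\end{equation}
Fix $l_1,\dots,l_m$, with maximum $j$. Write $\Pi=\prod_iD_{l_i}$ and $\Pi^\Omega=\prod_iP_{l_i}*\1_{\Omega_{l_i}}$.

We first insert a stopping condition for $g$. For $l>j$, let $\chi_l(y_0,u,v')$ be the indicator of the event that $g$ has mean at most $\beta$ on all the cubes $y_0+u+2Q_{l'}(v')$, $j<l'\le l$. Set
$$\widetilde\Sigma(y_0,u,v)=\sum_{l>j}\int_{Q_l(v)}P_l(v-v')\,\1_{E_l}(y_0+u+v+v')\,g(y_0+u+2v')\,\chi_l(y_0,u,v')\,dv'.$$
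Fix $y$ and $|t|\le2\rho_l$ with $x=y-t\in E_l$. Let $(u,v)$ be uniform in $U\times V$, and take $y_0=y-u-2v$ and $v'=v-t$. With probability at least $3/4$ we have $v'\in Q_l(v)$. In that case the cubes in the definition of $\chi_l$ contain $y$ and $y-2t$, and hence $x$. They belong to the dyadic grid translated by $y-2v$, which is a uniformly random translate. As $\widetilde Mg(x)\le\beta/4$, both $v'\in Q_l(v)$ and $\chi_l=1$ hold with probability at least $1/2$. By \eqref{fine},
$$\Sigma_{>j}(y)\le2\,\av{\widetilde\Sigma(y-u-2v,u,v)}{U\times V}.$$
Note also that $\widetilde\Sigma(y_0,u,v)\le\Theta(y_0+u+2v)$.

Next, \eqref{coarse} shows that $\Pi(y_0+u+2v)$ differs by at most $C^m\eta\,\Pi^\Omega(y_0+u+2v)$ from
$$\Pi^\circ(y_0,u,v)=\int a(u)b(v)\prod_ik_{l_i}(t_i)\,dt_1\cdots dt_m,$$
where
$$a(u)=\prod_ig(y_0-u-2t_i),\qquad b(v)=\prod_i\1_{E_{l_i}}(y_0+v-t_i).$$
Consequently,
\begin{equation}\label{transfer}
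\int\Pi\,\Sigma_{>j}\le2\int\av{\Pi^\circ\widetilde\Sigma}{U\times V}\,dy_0+C^m\eta\int\Pi^\Omega\Theta.
\end{equation}

For fixed $y_0,t_1,\dots,t_m$, let $\bar a=\av aU$ and $\bar b=\av bV$. We apply Lemma~\ref{product} with
$$H_l(u,v')=\1_U(u)\,a(u)\,g(y_0+u+2v')\,\chi_l(y_0,u,v'),\qquad\gamma'=\log(1/\eta).$$
Lemma~\ref{single} gives $I_l\le\beta\bar a$. Since $H_l\le1$, the definition of $\chi_l$ gives $\int\int_QH_l^\gamma\le\beta\bar a|U||Q|$. So (a) and (b) hold with $\delta=e(\beta\bar a+\eta)$. By \eqref{log},
$$\av{a\,b\,\widetilde\Sigma}{U\times V}\le C\log^2(1/\eta)\big(\beta\,\bar a\,\bar b+\eta\1_{\{\bar b>0\}}\big).$$

Integrate this against $\prod k_{l_i}(t_i)\,dt_i\,dy_0$. The product $\bar a\bar b$ yields $\int\av{\Pi^\circ}{U\times V}\,dy_0$, which is at most $\int\Pi+C^m\eta\int\Pi^\Omega$. If $\bar b>0$, then $y_0-t_i\in\Omega_{l_i}$ for all $i$, because $L\geq nK$. So the indicator yields at most $\int\Pi^\Omega$. Returning to \eqref{transfer}, we find
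$$\int\Pi\,\Sigma_{>j}\le C\log^2(1/\eta)\Big(\beta\int\Pi+C^m\eta\int\Pi^\Omega(1+\Theta)\Big).$$

By \eqref{duals}, the sum of $\int\Pi^\Omega(1+\Theta)$ over $l_1,\dots,l_m$ is at most $(CmK)^{m+1}$. If $C_0$ is large, then $C^m\eta(CmK)^{m+1}\le\beta^m$ for $m\le m_0$. Thus \eqref{recursion} becomes
$$X_{m+1}\le BX_m+2B^m,\qquad B=Cm_0\beta\log^2(1/\eta)\le C\beta\log^5K.$$
It follows that $X_{m_0}\le2m_0B^{m_0-1}$. Since $B\geq1/K$, this gives $\|\Sigma\|_{m_0}\le CB$.
\end{proof}

\section{Reduction of the complexity}

An arbitrary selection has a complexity that depends on the number of scales. The next result replaces the complexity by a power of its logarithm, at a small cost in the value.

\begin{proposition}\label{reduce}
Let $0\le f,g\le1$ satisfy $\|f\|_2,\|g\|_2\le1$. Let $0<\theta\le\min(c_0,1/n)$, where $c_0$ is a small absolute constant. Given a selection $\{E_\rho\}$ of complexity at most $e^{1/\theta}$, there is a selection contained in $\bigcup E_\rho$, of complexity at most $\theta^{-134}$, whose value on $(f,g)$ is smaller by at most $C\theta$.
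\end{proposition}

Throughout this section, $s=\theta^{17}$ and $L_1$ is the power of two in $[\theta^{-60},2\theta^{-60})$. A dyadic cube has \emph{level} $i$ if its side is $2^{-i}$, and $\E_i$ denotes averaging over such cubes. Let $i(\rho)$ be the level of side $\rho/L_1$, and let $i_0\le i\le i_1$ be the levels attached in this way to $\mathcal R$. Note that \eqref{harnack} applies, with $\ep=\theta s$, to the difference of two points in a cube of side $n\rho/L_1$.

Write $e_\xi(y)=e^{2\pi\sqrt{-1}\,\xi\cdot y}$. We call a function $R$ \emph{uniform} on a cube $Q$ if $|\av{Re_{-\xi}}Q|\le s$ for all $\xi\in\R^n$. This property passes from the cubes of a partition of $Q$ to $Q$ itself. We first show that uniform functions are negligible.

\begin{lemma}\label{uniform}
Let $\tau$ be a dyadic stopping time with values in $[i_0,i_1]$. Suppose that $\|R\|_2\le1$ and that $R$ is uniform on each stopping cube. Let $\phi_\rho$ be the indicator of a union of cubes of level $i(\rho)$ on which $i(\rho)\le\tau$. Then, for every selection of complexity at most $J=e^{1/\theta}$,
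$$\sum_\rho\int_{E_\rho}|A_\rho(\phi_\rho R,g)|\le C\theta^7.$$
\end{lemma}

\begin{proof}
We use the $TT^*$ method. Let $L$ be the least power of two with $\ep_L\le s/J$. There are at most $C/\theta$ classes, and we fix one. Let $|h_l|\le\1_{E_l}$, and put
$$D_l=D_{\rho_l}(h_l,\phi_{\rho_l}R),\qquad D_l^+=D^+_{\rho_l}(\1_{E_l},|R|).$$
By duality and the symmetry of $A_\rho$, it suffices to prove
\begin{equation}\label{goal}
\Big\|\sum_lD_l\Big\|_2^2\le Cs/\theta.
\end{equation}
Recall from \eqref{duals} that $\|\sum_lD_l^+\|_2\le C$.

Fix $a\in L^2(\R^n)$ and $y_0$. We use the measure preserving change of variables $w=u+v'$, $z=y_0+u+2v'$. Define
$$m_i(w,z)=\E_i\big[a(2w+y_0-\cdot)R\big](z),\qquad H_l(u,v')=\max_{i(\rho_l)\le i\le\tau(z)}|m_i(w,z)|,$$
where an empty maximum is zero. Then $H_l$ decreases in $l$. Multiply \eqref{fine} by $a(u)$ and integrate in $u$. For fixed $w$, replace the kernel by its averages over the cubes of level $i(\rho_l)$ in the variable $z$. By \eqref{harnack}, for every $v$,
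\begin{equation}\label{average}
\begin{split}
\Big|\int a(u)D_l(y_0+u+2v)\,du\Big|\le{}&\iint k_l(v-v')\1_{E_l}(y_0+u+v+v')H_l(u,v')\,dv'du\\
&+Cs\int|a(u)|D_l^+(y_0+u+2v)\,du.
\end{split}
\end{equation}

Let $d=\rho_l/L_1$. We claim that, for every cube $X$ of side at least $nd$,
\begin{equation}\label{plancherel}
\int_{\R^n}\int_XH_l^2\,dv'du\le Cs^2\|a\|_2^2\,|X|.
\end{equation}
Put $X'=X+[-d,d]^n$ and $X''=X+[-2d,2d]^n$, so that $|X''|\le e^4|X|$. For fixed $w$, the variable $z$ ranges over $y_0+w+X$. Apply Doob's inequality on the cubes of level $i(\rho_l)$ that meet this set. The left side of \eqref{plancherel} is then at most
$$4\sum_Q|Q|\int_{\{w:\,Q\subset y_0+w+X'\}}\big|\av{a(2w+y_0-\cdot)R}Q\big|^2\,dw,$$
where the sum is over the stopping cubes $Q$ of side at most $d$. For any $z'\in Q$, the last integral involves only the values of $a$ on $z'-y_0-2X''$. By Plancherel's theorem and the uniformity of $R$ on $Q$, it is at most $2^{-n}s^2\int_{z'-y_0-2X''}|a|^2$. Averaging over $z'\in Q$ and summing over the disjoint cubes $Q$, we get \eqref{plancherel}.

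Tiling $\R^n$ by cubes of side $nd$ and using \eqref{harnack}, we also obtain
\begin{equation}\label{weighted}
\iint P_l(v-v')H_l^2\,dv'du\le Cs^2\|a\|_2^2.
\end{equation}

We can now estimate the diagonal terms in \eqref{goal}. By \eqref{average}, \eqref{weighted} and the Cauchy--Schwarz inequality, $\|D_l\|_2\le Cs|E_l|^{1/2}+Cs\|D_l^+\|_2$. Hence $\sum_l\|D_l\|_2^2\le Cs^2$.

For the terms $\int\overline{D_j}\sum_{l>j}D_l$, write $y=y_0+u+2v$ and make three changes. Replace $D_j$ by the integral in \eqref{coarse}. In the term of index $l$, discard the $v$ that lie within $2\rho_l$ of $\partial Q_l(v)$. Then apply \eqref{average} with
$$a(u)=\1_U(u)\overline{(\phi_{\rho_j}R)(y_0-u-2t)}.$$
The errors add up to at most $Cs\|\sum_lD_l^+\|_2^2\le Cs$. What remains is bounded by
$$\sum_j\iint k_j(t)\Big\langle b\sum_{l>j}I_l\Big\rangle_V\,dt\,dy_0,\qquad b(v)=\1_{E_j}(y_0+v-t),$$
with $I_l$ as in Lemma~\ref{product}.

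The functions $H_l$, $l>j$, vanish for $u\notin U^*$. By \eqref{weighted} and \eqref{plancherel}, conditions (a) and (b) of Lemma~\ref{product} hold with $\gamma=2$ and $\delta=Cs\,\av{|a|^2}U^{1/2}$. If $\bar b>0$, then $y_0-t\in\Omega_j$. So Lemma~\ref{product} and \eqref{log}, with $\eta=J^{-2}$, bound the last sum by
$$\frac{Cs}\theta\sum_j\iint k_j(t)\,\av{|R(y_0-2t-\cdot)|^2}U^{1/2}\Big(\av{\1_{E_j}(y_0-t+\cdot)}V+J^{-2}\1_{\Omega_j}(y_0-t)\Big)\,dt\,dy_0.$$
By \eqref{harnack} and the Cauchy--Schwarz inequality in $t$, this is at most
$$\frac{Cs}\theta\Big(\int_{\bigcup E_j}(P^*|R|^2)^{1/2}+\frac1J\int_{\bigcup\Omega_j}(P^*|R|^2)^{1/2}\Big).$$
The weak type bound for $P^*$ gives $\int_Y(P^*|R|^2)^{1/2}\le C|Y|^{1/2}$ for every set $Y$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduce}]
We divide the argument into three steps.

\emph{Step 1: removal of the uniform part.} Start with the remainder $R=f$ and go through the levels $i_0,\dots,i_1$ in order. On each cube $Q$ of the current level, as long as some coefficient $c=\av{Re_{-\xi}}Q$ has $|c|>s$, subtract $c\1_Qe_\xi$ from $R$. Each subtraction lowers $\|R\|_2^2$ by $|c|^2|Q|$. We thus obtain finitely many \emph{atoms} $c_\nu\1_{Q_\nu}e_{\xi_\nu}$, with
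$$|c_\nu|>s,\qquad\sum_\nu|c_\nu|^2|Q_\nu|\le1.$$
The remainder $R_i$ left after level $i$ is uniform on all cubes of level $i$.

Let $w_i$ be the sum of $|c_\nu|^2\1_{Q_\nu}$ over the atoms of level $i$, and put $\mathcal C_i=\sum_{i_0\le i'\le i}\E_{i'}w_{i'+1}$, with $\mathcal C_{i_0-1}=0$. Let $m_1=\lceil\theta^{-6}\rceil$. For $1\le m\le m_1$, let $\tau_m$ be the first $i$ with $\mathcal C_i\geq m\theta^2$, or $i_1$ if there is none. Put $R^m=R_{\tau_m}$. Let $\phi_i^m$ be the indicator of $\{(m-1)\theta^2\le\mathcal C_{i-1}<m\theta^2\}$, a set on which $i\le\tau_m$. Finally, let $S_i$ be the sum of the atoms of level at most $\min(i,\tau_{m_1})$. Then
\begin{equation}\label{split}
f-S_i=\sum_{m\le m_1}\phi_i^m(R_i-R^m)+\sum_{m\le m_1}\phi_i^mR^m+\1_{\{i>\tau_{m_1}\}}R^{m_1}.
\end{equation}

Let $Q$ be a cube of level $i$ on which $\phi_i^m=1$. On $Q$, the function $R_i-R^m$ is the sum of the atoms with level in $(i,\tau_m]$. For these atoms,
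$$\int_Q|R_i|^2-\int_Q|R^m|^2=\sum|c_\nu|^2|Q_\nu|=\int_Q(\mathcal C_{\tau_m-1}-\mathcal C_{i-1})\le\theta^2|Q|.$$
As $R^m$ is uniform on each of their cubes, its inner product with such an atom is at most $s|c_\nu||Q_\nu|\le|c_\nu|^2|Q_\nu|$ in modulus. Hence $\av{|R_i-R^m|^2}Q\le3\theta^2$.

Take $i=i(\rho)$ and apply $A_\rho(\cdot,g)$ to \eqref{split}. By \eqref{harnack}, the first sum gives at most $C\theta$ at every point. Lemma~\ref{uniform} applies to each of the $m_1$ terms of the second sum. The last term is supported in $Z=\{\mathcal C_{i_1}\geq m_1\theta^2\}$, and $|Z|\le\theta^4$. Its contribution is therefore at most $\|P^*(\1_Z|R^{m_1}|)\|_{4/3}\le C|Z|^{1/4}\le C\theta$. We conclude that \emph{every} selection of complexity at most $e^{1/\theta}$ satisfies
\begin{equation}\label{structured}
\sum_\rho\int_{E_\rho}|A_\rho(f-S_{i(\rho)},g)|\le C\theta.
\end{equation}

\emph{Step 2: the structured part.} From now on we keep only the atoms of level at most $\tau_{m_1}$. They satisfy $\sum|c_\nu||Q_\nu|\le s^{-1}$ and $\sum|Q_\nu|\le s^{-2}$. Let $g_\nu=\1_{Q_\nu}ge_{-\xi_\nu}$.

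We attach to $\nu$ a family of stopping cubes $Q'$. The first is $Q_\nu$. Inside each stopping cube, the next ones are the maximal dyadic cubes on which the mean of $g_\nu$ has changed by at least $\theta s$. By the orthogonality of martingale differences, their total measure is at most $2(\theta s)^{-2}|Q_\nu|$. For all $i$ not below the level of $Q_\nu$, the function $\E_ig_\nu$ is within $\theta s$ of
$$\sum_{Q'\text{ of level}\,\le i}d_{\nu,Q'}\1_{Q'},$$
where the $d_{\nu,Q'}$ are the successive differences of means, so that $|d_{\nu,Q'}|\le2$. Summing over all pairs $(\nu,Q')$, we have
$$\sum|Q'|\le2\theta^{-70},\qquad\sum|c_\nu||Q'|\le2\theta^{-53}.$$

Let $\ell(Q')$ be the side of $Q'$, and let $\Gamma_{Q'}$ be the set of points within $2\ell(Q')/L_1$ of its boundary. Define, with sums over pairs $(\nu,Q')$,
$$\Psi_\rho=\|k\|_1\sum_{\ell(Q')\geq L_1\rho}c_\nu d_{\nu,Q'}e_{2\xi_\nu}\1_{Q'},\qquad T_\rho=\sum_{\rho/L_1\le\ell(Q')<L_1\rho}|c_\nu|\1_{Q'},$$
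and put $\mathcal E=\theta s\sum_\nu|c_\nu|\1_{Q_\nu}+\sum_{\nu,Q'}|c_\nu|\1_{\Gamma_{Q'}}$. Since $|\Gamma_{Q'}|\le Cn|Q'|/L_1$, we have $\|\mathcal E\|_1\le C\theta$. We claim that
\begin{equation}\label{model}
|A_\rho(S_{i(\rho)},g)-\Psi_\rho|\le C(P_\rho*T_\rho+\mathcal E).
\end{equation}

The atoms of $S_{i(\rho)}$ with $\ell(Q_\nu)<L_1\rho$ contribute at most $P_\rho*T_\rho$. For the others, outside $\Gamma_{Q_\nu}$,
$$A_\rho(\1_{Q_\nu}e_{\xi_\nu},g)=\1_{Q_\nu}e_{2\xi_\nu}\,(k_\rho*g_\nu).$$
With an error $C\theta s$, we may replace $g_\nu$ here by $\E_{i(\rho)}g_\nu$, and then by the sum of $d_{\nu,Q'}\1_{Q'}$ over $\ell(Q')\geq\rho/L_1$. The cubes with $\ell(Q')<L_1\rho$ are again absorbed by $P_\rho*T_\rho$. For the remaining cubes, $k_\rho*\1_{Q'}=\|k\|_1\1_{Q'}$ outside $\Gamma_{Q'}$. This proves \eqref{model}.

\emph{Step 3: the new selection.} Call $\rho\in\mathcal R$ \emph{active} at $x$ if $x$ lies in a stopping cube $Q'$ of side $L_1\rho$, or if $\E_{i(\rho)}(P_\rho*T_\rho)(x)>\theta$. Let $\Omega_\rho$ be the set where $\rho$ or $2\rho$ is active. It is a union of cubes of level $i(\rho)$, and
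$$\sum_\rho|\Omega_\rho|\le C\theta^{-70}+C\theta^{-54}\log L_1\le J_1:=\theta^{-71}.$$
If $\rho$ is not active at $x$, then $\Psi_\rho(x)=\Psi_{2\rho}(x)$ and, by \eqref{harnack}, $P_\rho*T_\rho(x)\le2\theta$.

Let $x\in E_\rho$. If $\rho$ is active at $x$, put $\rho'(x)=\rho$. Otherwise, let $\rho'(x)\in\mathcal R$ be the largest scale such that no scale in $[\rho,\rho']$ is active at $x$. In both cases, \eqref{model} gives
\begin{equation}\label{move}
|A_\rho(S_{i(\rho)},g)(x)-A_{\rho'}(S_{i(\rho')},g)(x)|\le C(\theta+\mathcal E(x)).
\end{equation}
We have $x\in\Omega_{\rho'}$, unless $\rho'=\max\mathcal R$ and this scale is not active. In that exceptional case $\Psi_{\rho'}=0$, so $|A_\rho(S_{i(\rho)},g)(x)|\le C(\theta+\mathcal E(x))$. We discard such points.

We also discard the points that lie in more than $J_1/\theta$ of the sets $\Omega_\rho$. Finally, we discard the points $x$ that lie within $\theta\rho'/(nJ_1L_1)$ of the boundary of their cube of level $i(\rho')$. These last two sets have total measure at most $3\theta$, and $A_\rho(f,g)\le1$ on them.

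Let $E'_\rho$ consist of the remaining points with $\rho'(x)=\rho$. Shrink $\Omega_\rho$ to the part where $\sum_{\tilde\rho\geq\rho}\1_{\Omega_{\tilde\rho}}\le J_1/\theta$, which is still a union of cubes of level $i(\rho)$. These sets show that $\{E'_\rho\}$ has complexity at most $nJ_1L_1/\theta\le\theta^{-134}\le e^{1/\theta}$. Apply \eqref{structured} to both selections and integrate \eqref{move}. It follows that the value has dropped by at most $C\theta$.
\end{proof}

\section{The dimension-free endpoint estimate}

\begin{proof}[Proof of Theorem~\ref{endpoint}]
We first reduce to the case $n\le5/\la$. Let $d=\lceil8/\la\rceil$, so that $d\le5/(\la/2)$. If $n\le d$, it is enough to replace $\la$ by $\la/2$. If $n>d$, let $\omega_1,\dots,\omega_d$ be independent uniform points of $S^{n-1}$, and let $H$ be their span.

For $x$ in the level set, there is $R$ such that the function
$$\phi(\omega)=\frac1R\int_0^R\1_F(x-t\omega)\1_G(x+t\omega)\,dt\in[0,1]$$
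has mean $\mu>\la$. Given $H$, each $\omega_i$ is uniform on the unit sphere of $H$. The mean of $\phi$ over that sphere is therefore the conditional expectation of $d^{-1}\sum\phi(\omega_i)$ given $H$. It has expectation $\mu$ and variance at most $\mu/d$. By Chebyshev's inequality, it exceeds $\la/2$ with probability at least $1/2$.

So the level set has measure at most twice the expected measure of the set where the $d$-dimensional operator $BI_1^*$, taken along $H$, exceeds $\la/2$. Apply the $d$-dimensional estimate on each translate of $H$. Integrating over $H^\perp$ with the Cauchy--Schwarz inequality completes the reduction.

Assume now that $n\le5/\la$. By \eqref{dyadic}, $BI_1^*(\1_F,\1_G)\le C\min(P^*\1_F,P^*\1_G)$, so the level set has finite measure. After a dilation we may assume that this measure is $2$. We must show that
\begin{equation}\label{final}
\la\le C|F||G|\log^8(2/\la).
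\end{equation}
The weak type bound for $P^*$ gives $|F|,|G|\geq c\la$. Let $K=(2/\la)^{C_2}$ and $\beta=C_3|G|\log K$, where $C_2$ and $C_3$ are large absolute constants. Then $|F|,|G|\geq1/K$. If $|F|>1$ or $\beta>1$, then \eqref{final} already follows. We therefore assume $|F|,\beta\le1$.

Use the bounds for $W^*$ and $\widetilde M$ on $L^p$ with $p'=\log K$. They show that the set $\{W^*\1_G+\widetilde M\1_G>\beta/4\}$ has measure at most $1/2$. By \eqref{dyadic}, we can then find a finite $\mathcal R$ and a bounded selection outside this set whose value on $(\1_F,\1_G)$ is at least $c\la$. Its complexity is finite.

If the current bound $J$ for the complexity exceeds $K$, apply Proposition~\ref{reduce} with $\theta=c_1\la/\log J$, where $c_1$ is small. The new bound is $(\log J/(c_1\la))^{134}$. This is at most $\sqrt J$ when $C_2$ is large in terms of $c_1$. Repeat until the bound is at most $K$. Since $\log J$ is at least halved each time, the total loss in the value is at most $Cc_1\la$.

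For small $c_1$, we end with a selection of complexity at most $K$ and value at least $c\la/2$. Proposition~\ref{moments} bounds this value by $C\beta|F|\log^7K$, which is \eqref{final}.
\end{proof}

The logarithm in Theorem~\ref{endpoint} is one source of the $\ep$ in Theorem~\ref{main}, since the example in Section 2 lives at the level $\la\approx1/\al$. In particular, at $r=1$ we obtain only the bound $C_\ep n^\ep$ for $BM$. This leaves the following problem.

\begin{question}
Is the norm of $BM:L^p(\R^n)\times L^q(\R^n)\to L^r(\R^n)$ comparable to $n^{1/r-1}$ for all $p,q>1$ with $r\le1$?
\end{question}

Our proof depends on positivity. The singular kernels $y_j/|y|^{n+1}$ have the same radial smoothness as the Poisson kernel, so the example of Section 2 does not apply to them.

\begin{question}
Do the bilinear Riesz transforms $c_n\,\mathrm{p.v.}\int f(x-y)g(x+y)\,y_j|y|^{-n-1}\,dy$, and their commutators with $BMO$ functions in a suitable normalization, obey dimension-free bounds for $1/2<r<1$?
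\end{question}

\begin{thebibliography}{99}

\bibitem{AG1} N. J. Alves and L. Grafakos, \emph{The full boundedness range of the bilinear maximal function}, arXiv:2612.21235.

\bibitem{AG2} N. J. Alves and L. Grafakos, \emph{The bilinear Hilbert transform in the full range of exponents}, arXiv:2612.22828.

\bibitem{BDMT} \'A. B\'enyi, W. Dami\'an, K. Moen and R. H. Torres, \emph{Compactness properties of commutators of bilinear fractional integrals}, arXiv:1310.3865.

\bibitem{BMMST} \'A. B\'enyi, J. M. Martell, K. Moen, E. Stachura and R. H. Torres, \emph{Boundedness results for commutators with BMO functions via weighted estimates: a comprehensive approach}, arXiv:1710.08515.

\bibitem{B} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990), 140--161.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971), 107--115.

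\bibitem{G} L. Grafakos, \emph{On multilinear fractional integrals}, Studia Math. 102 (1992), 49--56.

\bibitem{GK} L. Grafakos and N. Kalton, \emph{Some remarks on multilinear maps and interpolation}, Math. Ann. 319 (2001), 151--180.

\bibitem{GLLZ} L. Grafakos, L. Liu, S. Lu and F. Zhao, \emph{The multilinear Marcinkiewicz interpolation theorem revisited: the behavior of the constant}, J. Funct. Anal. 262 (2012), 2289--2313.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

\bibitem{KS} C. E. Kenig and E. M. Stein, \emph{Multilinear estimates and fractional integration}, Math. Res. Lett. 6 (1999), 1--15.

\bibitem{L} M. T. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. 151 (2000), 35--57.

\bibitem{S70} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Studies 63, Princeton University Press, 1970.

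\bibitem{S83} E. M. Stein, \emph{Some results in harmonic analysis in $\R^n$, for $n\to\infty$}, Bull. Amer. Math. Soc. 9 (1983), 71--73.

\bibitem{SS} E. M. Stein and J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{W} M. N. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012), 1667--1688.

\end{thebibliography}

\end{document}
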